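\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Col}{\operatorname{Col}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{On the structure of generic subshifts over countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pavlov and Schmieding described the generic subshift in the closure of the infinite totally transitive $\Z$-subshifts, and asked for analogous results over other groups. We give such results for every countably infinite group $G$. Our setting is the closure $\bC$ of the faithful factors of proper coloring shifts, which for $G=\Z$ is exactly their space.

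A generic subshift in $\bC$ is free, minimal and uniquely ergodic, even when $G$ is not amenable. Its invariant measure is weakly mixing and has zero Rokhlin entropy, its automorphism group is the center of $G$, and it has no proper faithful symbolic factor. Conjugacy-invariant properties obey a zero-one law. Finally, a measure-theoretic property holds for the generic subshift if and only if it is generic among the actions weakly contained in a Bernoulli shift.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $G$ be a countably infinite group. The subshifts over $G$ form a Polish space $\bS$, in which two subshifts are close when they have the same patterns on a large finite set. A property is \textit{generic} in a closed subspace of $\bS$ if it holds on a residual subset of that subspace.

For $G=\Z$, generic subshifts were studied by Pavlov and Schmieding \cite{PS}, following Hochman's work on Cantor systems \cite{Hoc08}. The richest picture appears in the closure of the infinite totally transitive subshifts. There a generic subshift is minimal and uniquely ergodic, has zero entropy and no automorphisms besides the shifts, and its invariant measure inherits the generic properties of measure-preserving transformations. The proofs use Rauzy graphs, Krieger's embedding theorem and the Jewett--Krieger theorem. Pavlov and Schmieding ask how much of their theory survives over more general groups.

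Later work shows that the whole space $\bS$ depends delicately on the group; see \cite{Dou,DMT}, and already \cite{Hoc12} for $\Z^d$. Total transitivity does not remove this dependence. For instance, the boundary action of the free group $F_2$ is an infinite, totally transitive, minimal shift of finite type. It is therefore an isolated point of $\bS$, and it has no invariant probability measure.

We replace total transitivity by a condition that is equivalent to it over $\Z$ after taking closures. A \textit{coloring shift} is the set of proper colorings of a Cayley graph of finite degree on $G$, not necessarily connected, with more colors than the degree. Let $\bF$ be the set of factors of coloring shifts on which $G$ acts faithfully, and let $\bC$ be its closure in $\bS$.

For $G=\Z$, the space $\bC$ is the closure of the infinite totally transitive subshifts. If $G$ has no nontrivial finite normal subgroup, it consists of the nontrivial subshifts which are limits of factors of \textit{every} free Cantor action (Proposition~\ref{identify}). Thus it is the bottom class for Elek's topological weak containment \cite{Ele,Ber}.

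\begin{theorem}\label{main}
Let $G$ be any countably infinite group. A generic subshift $X$ in $\bC$ has the following properties:
\begin{enumerate}
\item $X$ is free and minimal (Theorem~\ref{freemin}).
\item $X$ is uniquely ergodic, and its invariant measure $\mu_X$ is weakly mixing (Theorem~\ref{ue}).
\item $X$ has generating clopen partitions of arbitrarily small Shannon entropy. Hence $\mu_X$ has zero Rokhlin entropy, and $X$ has zero topological entropy if $G$ is amenable (Corollary~\ref{entropy}).
\item A factor map from $X$ onto a subshift with more than one point is a conjugacy, unless a nontrivial finite normal subgroup of $G$ acts trivially on the image (Theorem~\ref{prime}).
\item Every endomorphism of $X$ is the shift by a central element of $G$ (Theorem~\ref{aut}).
\item The conjugates of $X$ are dense in $\bC$, and $X$ embeds in every member of $\bF$ (Theorem~\ref{zeroone}).
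\end{enumerate}
In addition, every conjugacy-invariant subset of $\bC$ with the Baire property is meager or residual (Theorem~\ref{zeroone}).
\end{theorem}

Our second result determines all generic properties of the measure $\mu_X$. In the Polish space of measure-preserving actions of $G$ on $[0,1]$, let $\cA$ be the closure of the isomorphism class of the Bernoulli action on $[0,1]^G$. These are the actions weakly contained in the Bernoulli action, or equivalently in every free action \cite{AW}. When $G$ is amenable, $\cA$ is the space of all actions \cite{FW}.

\begin{theorem}\label{maincorr}
Let $G$ be any countably infinite group, and let $P\subset\cA$ be an isomorphism-invariant set with the Baire property. Then $P$ is residual in $\cA$ if and only if, for generic $X\in\bC$, the system $(X,\mu_X)$ is isomorphic to a member of $P$.
\end{theorem}

This extends the correspondence theorems of \cite{Hoc08,PS}, which are topological relatives of the Glasner--King theorem \cite{GK}, from $\Z$ to all groups. It also shows that a generic action in $\cA$ has a free, minimal, uniquely ergodic symbolic model (Corollary~\ref{model}).

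The closest earlier results over general groups concern the closure of the strongly irreducible subshifts, which contains $\bC$. Frisch and Tamuz \cite{FT} proved that zero entropy is generic there for finitely generated amenable groups. Minimality and forms of freeness were shown to be generic there in \cite{FTV,GTWZ,FSZ}, so (1) is a variant of known results. Bowen \cite{Bow} proved that zero Rokhlin entropy is generic among measures weakly contained in a Bernoulli shift. Free uniquely ergodic Toeplitz subshifts over residually finite groups were constructed in \cite{CCG}. We know of no earlier zero-one law, generic unique ergodicity or correspondence theorem for subshifts over arbitrary groups.

Two tools replace the one-dimensional machinery. The first is an embedding theorem (Theorem~\ref{embed}): every open subset of $\bC$ contains a copy of one standard shift of finite type, and the embedding can follow a prescribed block map outside a set of small density. Embedding theorems for abelian and for many amenable groups appear in \cite{Mey,Bla}. Our source is so sparse that no entropy theory is needed. The idea of storing a coloring in a sparse set comes from Seward and Tucker-Drob \cite{ST}, and a related marker lemma is proved in \cite{BCR}.

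The second tool (Proposition~\ref{derandom}) is a block map whose output looks independent under \textit{every} invariant measure on its domain. It combines the method of conditional expectations, used for continuous colorings by Bernshteyn \cite{Ber}, with the mass transport principle.

Our results do not cover everything in \cite{PS}. We prove nothing about topological mixing, word complexity or dimension groups, and we do not treat the analogue of their transitive class. We also do not know whether Theorem~\ref{main} holds in the closure of all faithful strongly irreducible subshifts.

Section~\ref{defs} contains definitions and preliminary results. Section~\ref{space} proves the embedding theorem and the zero-one law. Section~\ref{measures} treats invariant measures, and Section~\ref{autos} treats factors and automorphisms.

\section{Definitions and preliminaries}\label{defs}

\subsection{General symbolic dynamics definitions}
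Alphabets are finite sets, identified with subsets of $\Z$ when necessary. We write $[k]=\{1,\dots,k\}$. The group acts on $A^G$ by $(gx)(h)=x(g^{-1}h)$, and a \textit{subshift} is a nonempty closed invariant subset of some $A^G$. It is \textit{faithful} if no $g\ne e$ fixes all of its points, and \textit{free} if no $g\neq e$ fixes any of them.

A \textit{window} is a finite symmetric subset of $G$ containing $e$. A pattern $u\in A^F$ \textit{occurs at $g$} in $x$ if $x(gh)=u(h)$ for all $h\in F$, and $[u]$ is the set of points in which it occurs at $e$. We put $X_F=\{x|_F \mid x\in X\}$.

A \textit{block map} is a continuous equivariant map $\phi$ between subshifts. It has a window $W$, meaning that $\phi(x)(e)$ depends only on $x|_W$, and it extends to a block map between full shifts.

The sets $[X,E]=\{Y\in\bS\mid Y_E=X_E\}$ form a basis of compact open sets for $\bS$. Let $\bS(X)$ be the set of subshifts contained in $X$, and let $\bC(X)=\bC\cap\bS(X)$. A block map $\phi$ on $X$ induces a continuous map $Y\mapsto\phi(Y)$ on $\bS(X)$.

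If $X$ is a shift of finite type (SFT), then $\bS(X)$ is open, so $\bC(X)$ is the closure of $\bF\cap\bS(X)$. A conjugate of an SFT is an SFT. We will often use two consequences:
\begin{itemize}
\item if $X\in\bF$ is an SFT, then $\bC(X)$ is a nonempty open subset of $\bC$;
\item a conjugacy between SFTs $X$ and $X'$ induces a homeomorphism from $\bC(X)$ onto $\bC(X')$.
\end{itemize}

\subsection{Coloring shifts and marker shifts}
For a window $S$ and $k\ge|S|$, the associated coloring shift is
\[
\Col(S,k)=\{c\in[k]^G \mid c(g)\ne c(gs)\text{ for all } g\in G,\ s\in S\setminus\{e\}\}.
\]
Any set of $k$ colors may be used in place of $[k]$. Full shifts are the case $S=\{e\}$.

Every site has fewer than $k$ neighbors, so every proper partial coloring extends to a point of $\Col(S,k)$. Given an auxiliary coloring $c\in\Col(S,m)$, the extension can be done by a local rule. In round $i=1,\dots,m$, each uncolored site $g$ with $c(g)=i$ takes the least color not yet used by its neighbors.

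Let $b\in\Col(S,k)$ and let $\pi$ be a proper coloring of a set $P\subset G$. To \textit{plant} $\pi$ in $b$, we use $\pi$ on $P$, keep $b$ outside $PS$, and fill $PS\setminus P$ by the rule above, with $b$ as the auxiliary coloring.

\begin{definition}
Let $L\ne\{e\}$ be a window and put $N=|L^3|+1$. For $z\in\{0,\dots,N\}^G$, the points of $D(z)=\{g\mid z(g)\ne0\}$ are the \textit{markers} of $z$, and $z(d)$ is the \textit{label} of the marker $d$. The \textit{marker shift} $Z_L$ is the SFT defined by:
\begin{enumerate}
\item[(M1)] $d^{-1}d'\notin L$ for distinct markers $d,d'$;
\item[(M2)] $z(d)\ne z(d')$ for distinct markers $d,d'$ with $d^{-1}d'\in L^3$;
\item[(M3)] $D(z)L=G$.
\end{enumerate}
We write $Z_L^-$ for the SFT of points of $Z_L$ which omit the label $N$.
\end{definition}

A configuration satisfying (M1) and (M2) can be \textit{completed} to a point of $Z_L$, using an auxiliary coloring in $\Col(L^3,m)$. In round $i$, each site $g$ of color $i$ with no marker in $gL$ becomes a marker, with the least label not used in $gL^3$. The new labels are less than $N$.

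Let $g\neq e$. Put the label $1$ at $e$ and, if $g\notin L$, the label $2$ at $g$. Completing gives $z\in Z_L^-$ with $z(e)\ne z(g)$. So the coordinate functions on $Z_L^-$ are pairwise distinct, and $Z_L^-$ and $Z_L$ are faithful.

If $J$ is a window with $J^2\subset L$, then the sets $dJ$ for $d\in D(z)$ are disjoint. Hence for every invariant probability measure $\nu$ on $Z_L$ and every finite $F\subset G$,
\begin{equation}\label{density}
\nu\{z\mid e\in D(z)F\}\le |F|/|J|.
\end{equation}

The following notion is a variant of the map extension property of \cite{Mey,PoS}.

\begin{definition}
A subshift $X\subset A^G$ is \textit{repairable} with window $T$ if, for every $m\ge|T|$, there is a block map $\rho\colon\Col(T,m)\times A^G\to X$ with $\rho(c,x)=x$ whenever $x\in X$.
\end{definition}

\begin{lemma}\label{repair}
Coloring shifts and the shifts $Z_L$ and $Z_L^-$ are repairable. Conjugates and finite products of repairable subshifts are repairable. If $X\subset A^G$ is repairable with window $T$, then:
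\begin{enumerate}
\item for $m=|T|$ there is a factor map $f\colon\Col(T,[m]\times A)\to X$ with $f(c,x)=x$ for all $c\in\Col(T,m)$ and $x\in X$;
\item if $L\supset T$, there are block maps into $X$ from $Z_L$ and from every coloring shift $\Col(L,m)$;
\item every free action on a compact zero-dimensional space has a continuous equivariant map into $X$, and every free measure-preserving action has a measurable one.
\end{enumerate}
\end{lemma}

\begin{proof}
To repair a coloring, erase the color of every site which agrees with a neighbor, and extend. To repair a marker configuration, erase all markers involved in a violation of (M1) or (M2), and complete. For $Z_L^-$, first erase the label $N$. Products are repaired coordinatewise. If $\psi\colon X\to X'$ is a conjugacy and $\chi$ extends $\psi^{-1}$ to the full shift, then $(c,x')\mapsto\psi\rho(c,\chi x')$ repairs $X'$.

For (1), let $f(c')=\rho(c',x)$, where $x$ is the second coordinate of $c'$.

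For (2) and (3) it suffices to map into $\Col(T,m)$ for some $m\geq|T|$, since we may then apply $\rho$ with a constant second argument. For $\Col(L,m)$ use the inclusion. Given $z\in Z_L$, color $g$ by the pair $(w,z(gw))$, where $w$ is the first element of $L$, in a fixed order, with $gw\in D(z)$. Suppose that $g$ and $gt$ get the same color, with $t\in L\setminus\{e\}$. Then $gw$ and $gtw$ are distinct markers with the same label and $w^{-1}tw\in L^3$, contradicting (M2).

A free action on a compact zero-dimensional space has a finite clopen partition whose atoms $U$ satisfy $tU\cap U=\varnothing$ for $t\in T\setminus\{e\}$. Coding by this partition gives a proper coloring. In the measurable case, use the fact that a Borel graph of degree at most $\Delta$ has a Borel coloring with $\Delta+1$ colors \cite[Prop.~4.6]{KST}.
\end{proof}

In particular, $Z_L$ and $Z_L^-$ belong to $\bF$.

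\begin{lemma}\label{flex}
Let $f\colon\Col(S,k)\to X$ be a factor map with window $W$, where $X$ has more than one point.
\begin{enumerate}
\item The set $H_X=\{h\mid x(h)=x(e)\text{ for all }x\in X\}$ is finite. Hence the kernel of the action on $X$ is a finite normal subgroup.
\item If $X$ is faithful and $g\ne e$, there are infinitely many $p\in G$ such that $x(p)\ne x(gp)$ for some $x\in X$.
\item Some pattern of $X$ does not occur in some point of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At least two symbols occur in $X$. If $h\notin WSW$, then $W$ and $hW$ can be colored independently, so we can prescribe different symbols at $e$ and $h$. The kernel is contained in $H_X$.

(2) The condition on $p$ is that $p^{-1}gp\notin H_X$. If $g$ has infinitely many conjugates, the claim follows from (1). Otherwise the centralizer of $g$ is infinite. Faithfulness gives one suitable $p$, and its product on the left with any element of the centralizer is also suitable.

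(3) Let $\rho$ be the repair map for $\Col(S,k)$ constructed above, and fix $c\in\Col(S,k)$. For uniformly random $\omega\in[k]^G$, put $x=f\rho(c,\omega)$. There is a window $V$ such that $x(g)$ depends only on $\omega|_{gV}$. Any symbol of $X$ can be forced at $g$ by prescribing $\omega$ on $gWS$. So $x(g)$ takes any given value with probability at most $1-\eta$, where $\eta=k^{-|WS|}$.

Choose $F\subset G$ with $|F|=n$ such that the sets $hV$, $h\in F$, are disjoint, and fix $u\in X_F$. The event that $u$ occurs at $g$ has probability at most $(1-\eta)^n$. It is mutually independent of all but at most $(n|V|)^2$ of the other such events. For large $n$, the Lov\'asz Local Lemma \cite[Ch.~5]{AS} and compactness give an $\omega$ for which none of them happens.
\end{proof}

\section{The space $\bC$ of limits of factors of coloring shifts}\label{space}

We begin with our main tool. Here a window is \textit{sufficiently large} if it contains a certain finite set depending on the data.

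\begin{theorem}\label{embed}
Let $K$ and $K'$ be coloring shifts, let $f\colon K\to X$ be a factor map onto a faithful subshift, and let $\beta\colon K'\to K$ be a block map. Let $E$ be a window and $\epsilon>0$. For every sufficiently large window $R$, with $L=R^3$, there are block maps $\kappa\colon Z_L\to K'$ and $\Phi\colon Z_L\to K$ such that $\psi=f\Phi$ has the following properties:
\begin{enumerate}
\item $\psi$ is injective;
\item every pattern of $X_E$ occurs in every point of $\psi(Z_L)$;
\item $\nu\{z\mid\psi(z)(e)\ne f\beta\kappa(z)(e)\}<\epsilon$ for every invariant probability measure $\nu$ on $Z_L$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $K=\Col(S,k)$ and let $W$ be a window for $f$. We say that a proper partial coloring \textit{forces} a pattern at a site if the pattern occurs there in $f(c)$ for every $c\in K$ extending the coloring.

We first modify $\beta\kappa(z)$ so that its image omits a pattern $Q$. Around each marker we then plant many copies of $Q$, which locate the marker approximately, and a sparse set of single symbols, which give its exact position and its label.

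\smallskip
\textit{Step 1: a background omitting a pattern.}
By Lemma~\ref{flex}(3), there are a pattern $u$ of $X$ and a point $x_0\in X$ in which $u$ does not occur. Choose a proper coloring $\pi_0$ of a window $P$ which forces $u$ at $e$. Choose a window $J\supset PS$ with $|J|>2|PSW|/\epsilon$.

When $R$ is sufficiently large, Lemma~\ref{repair}(2) gives block maps $\kappa\colon Z_L\to K'$ and $Z_L\to Z_{J^2}$. Let $D_0(z)$ be the marker set of the image of $z$ in $Z_{J^2}$. The sets $dP$, for $d\in D_0(z)$, are pairwise disjoint and nonadjacent. Let $b(z)\in K$ be obtained from $\beta\kappa(z)$ by planting a translate of $\pi_0$ at each $d\in D_0(z)$.

For every $g$, the pattern $u$ occurs in $f(b(z))$ at some point of $gJ^2$. Let $E_Q$ be a window containing $J^2\cdot\operatorname{dom}(u)$, and put $Q=x_0|_{E_Q}$. Then $Q$ occurs in no $f(b(z))$. Note that $Q$ does not depend on $R$.

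\smallskip
\textit{Step 2: the planted patterns.}
Put $V_0=WSWE_Q$. Place finitely many suitable colorings far apart, extend them to a point of $K$, and restrict to a large window. This gives a window $P_1\supset V_0$, a proper coloring $\pi_1$ of $P_1$, and a set $\Lambda\subset P_1$ with $|\Lambda|>2|V_0|$, such that $\pi_1$ forces $Q$ at every point of $\Lambda$ and forces every pattern of $X_E$ somewhere. Put
\[
V_1=P_1SWE_Q,\qquad V_2=\Lambda V_1^{-1},\qquad H=P_1^4.
\]
Call two sites $y,y'$ \textit{close} if $y^{-1}y'\in H$.

We now choose finite sets called \textit{clusters}, so that sites in different clusters are never close. The first cluster is $\{e\}$. For each $g\in V_2\setminus\{e\}$ in turn, Lemma~\ref{flex}(2) lets us choose a cluster $\{p_g,gp_g\}$ and a point $c_g\in K$ with
\[
f(c_g)(p_g)\ne f(c_g)(gp_g).
\]
None of these choices depends on $R$, and we require $R$ to contain $H$ and all these clusters.

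The number of labels of $Z_L$ satisfies $N\le|R|^9+1$, so $t=\lceil\log_2N\rceil$ is $O(\log|R|)$. Each site is close to only $|H|$ sites. So when $|R|$ is large, we can choose $t$ further clusters $\{y_1\},\dots,\{y_t\}$ inside $R$. Let $I$ be the union of all clusters other than $\{e\}$.

Fix distinct symbols $a_0,a_1$ of $X$, and proper colorings $\tau_0,\tau_1$ of $W$ which force them at $e$. Assign distinct binary words of length $t$ to the $N$ labels. Define $\Phi(z)$ by planting in $b(z)$, for every $d\in D(z)$:
\begin{itemize}
\item the translate of $\pi_1$ on $dP_1$;
\item the translate by $d$ of $c_g|_{\{p_g,gp_g\}W}$, for each $g\in V_2\setminus\{e\}$;
\item the translate of $\tau_j$ on $dy_iW$, for each $i\le t$, where $j$ is the $i$th bit of the word assigned to $z(d)$.
\end{itemize}
Since $RHR\subset L$, condition (M1) shows that sites in clusters translated by different markers are never close. Since $P_1SP_1\subset H$, the planted pieces are pairwise disjoint and nonadjacent. So $\Phi$ is a well-defined block map into $K$.

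Property (2) holds by the choice of $\pi_1$. The symbols $\psi(z)(e)$ and $f\beta\kappa(z)(e)$ can differ only if
\[
e\in D_0(z)PSW\ \cup\ D(z)(I\cup\{e\})P_1SW.
\]
By \eqref{density}, this has probability at most $\epsilon/2+(|I|+1)|P_1SW|/|R|$. Since $|I|=O(\log|R|)$, property (3) holds for large $R$.

\smallskip
\textit{Step 3: injectivity.}
Suppose that $\psi(z)=\psi(z')=x$. Since $Q$ does not occur in $f(b(z'))$, every occurrence of $Q$ in $x$ overlaps a site where $x$ differs from $f(b(z'))$. So $Q$ can occur in $x$ only at points of
\[
D(z')V_1\ \cup\ D(z')IV_0.
\]

Let $d\in D(z)$. Then $Q$ occurs in $x$ at every point of $d\Lambda$. Consider the sites $y\in D(z')I$ for which $yV_0$ meets $d\Lambda$. Any two of them are close, because $V_0\Lambda^{-1}\Lambda V_0^{-1}\subset H$. So they lie in a single translated cluster, and there are at most two of them. As $|\Lambda|>2|V_0|$, the set $d\Lambda$ must meet $d'V_1$ for some $d'\in D(z')$. Thus $d'=dg$ with $g\in V_2$.

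Suppose that $g\ne e$, and consider the site $dgp_g=d'p_g$. Computed from $z$, the symbol of $x$ there is $f(c_g)(gp_g)$. Computed from $z'$, it is $f(c_g)(p_g)$. This is a contradiction, so $d\in D(z')$.

The symbols $x(dy_i)$ now show that $z(d)=z'(d)$. Exchanging the roles of $z$ and $z'$ gives $z=z'$.
\end{proof}

By a \textit{marker copy} we mean a subshift conjugate to some $Z_L$. Every marker copy is a repairable SFT in $\bF$.

\begin{corollary}\label{copies}
For any nonempty open sets $U_1,U_2\subset\bC$, there are conjugate marker copies $X_1,X_2$ with $\bC(X_i)\subset U_i$.
\end{corollary}

\begin{proof}
Each $U_i$ contains a set $[X,E]\cap\bC$ with $X\in\bF$. Apply Theorem~\ref{embed} to both, with $\beta$ the identity and the same $R$. By property (2), every subshift of $\psi(Z_L)$ lies in $[X,E]$.
\end{proof}

\begin{theorem}\label{zeroone}
Every conjugacy-invariant subset of $\bC$ with the Baire property is meager or residual. A generic $X\in\bC$ is conjugate to a member of every nonempty open subset of $\bC$, and it embeds in every member of $\bF$.
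\end{theorem}

\begin{proof}
Suppose that an invariant set is residual in a nonempty open set $U_1$, and let $U_2$ be any nonempty open set. With $X_1,X_2$ as in Corollary~\ref{copies}, the set is residual in $\bC(X_1)$, and hence in $\bC(X_2)\subset U_2$. Since $U_2$ was arbitrary, it is residual in $\bC$.

The same argument shows that the subshifts conjugate to a member of $U_1$ contain a dense open set. Intersecting over a countable basis gives the second claim. The last claim follows, because by Theorem~\ref{embed} every member of $\bF$ contains a marker copy $X'$, and $\bC(X')$ is nonempty and open.
\end{proof}

\begin{theorem}\label{freemin}
The set of free minimal subshifts is residual in $\bC$.
\end{theorem}

\begin{proof}
Let $g\ne e$. The shift $\Col(\{e,g,g^{-1}\},3)$ belongs to $\bF$, and $g$ fixes none of its points. A generic subshift embeds in all of these shifts, so it is free.

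Fix a window $E$. By Theorem~\ref{embed}(2), there is a dense open set of $Y\in\bC$ such that every pattern of $Y_E$ occurs in every point of $Y$. A subshift with this property for all $E$ is minimal.
\end{proof}

Members of $\bF$ are not minimal, by Lemma~\ref{flex}(3). So $\bC$ has no isolated points. Conjugacy classes are countable, so each of them is meager.

We can now justify the descriptions of $\bC$ given in the introduction.

\begin{proposition}\label{identify}
Suppose that $G$ has no nontrivial finite normal subgroup, and let $X$ be a subshift with more than one point. Then $X\in\bC$ if and only if, for every free action $\Omega$ on a compact zero-dimensional space, $X$ is a limit of symbolic factors of $\Omega$. For $G=\Z$, the space $\bC$ is the closure of the infinite totally transitive subshifts.
\end{proposition}

\begin{proof}
Let $X\in\bC$. By Theorem~\ref{embed}, every neighborhood of $X$ in $\bS$ contains $\bS(X')$ for some marker copy $X'$. By Lemma~\ref{repair}(3), $\Omega$ maps into $X'$.

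For the converse, take $\Omega$ to be a free member of $\bC$. Since block maps act continuously on $\bS$, each symbolic factor of $\Omega$ is a limit of factors of coloring shifts. So $X$ is such a limit. The approximating factors eventually have more than one point, so they are faithful by Lemma~\ref{flex}(1).

Now let $G=\Z$. Members of $\bF$ are infinite and mixing, hence totally transitive. Conversely, the Rauzy graphs of an infinite totally transitive subshift $X$ are primitive \cite[Sec.~6]{PS}. Fix one of them and a vertex $v$. For large $n$ and every $\ell>n$, choose a closed path of length $\ell$ at $v$ which uses every edge.

Take $L=\{-n,\dots,n\}$, and fill each gap between consecutive markers of $z\in Z_L$ with the path of the same length. This gives a factor of $Z_L$ with the same Rauzy graph as $X$. It has more than one point, so it lies in $\bF$.
\end{proof}

\section{Measure-theoretic properties for generic subshifts in $\bC$}\label{measures}

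All measures are invariant Borel probability measures, with the weak$^*$ topology. A \textit{Bernoulli factor} is the image of product Lebesgue measure on $[0,1]^G$ under a measurable equivariant map to some $A^G$. Let $\cM$ be the set of limits of Bernoulli factors on a common alphabet.

We approximate a measurable function on $[0,1]^G$ by one depending on finitely many digits of finitely many coordinates. This shows that every member of $\cM$ is a limit of images of uniform product measures on full shifts $\Sigma^G$ under block maps.

By Lemma~\ref{repair}(3), every member of $\bF$ supports a Bernoulli factor. Taking limits, every member of $\bC$ supports a measure in $\cM$.

\subsection{Unique ergodicity}

\begin{proposition}\label{derandom}
For every $\lambda\in\cM$ and every neighborhood $O$ of $\lambda$, there are a coloring shift $K$ and a block map $\omega$ on $K$ such that $\omega_*\nu\in O$ for every invariant measure $\nu$ on $K$.
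\end{proposition}

\begin{proof}
By composing with a block map, we may assume that $\lambda$ is the uniform product measure on $\Sigma^G$. Fix a window $V$ and an integer $n$. Choose $F\subset G$ with $|F|=n$ such that the sets $hV$, $h\in F$, are disjoint. For $g\in G$ and $x\in\Sigma^G$, put
\[
\cE_g(x)=\sum_{u\in\Sigma^V}\Big(\frac1n\,\#\{h\in F\mid u\text{ occurs at }gh\text{ in }x\}-|\Sigma|^{-|V|}\Big)^2 .
\]
This depends only on $x|_{gFV}$. For a partial configuration $\xi$, let $\cE_g(\xi)$ be the expectation of $\cE_g$ when the remaining sites are filled independently and uniformly. By independence, $\cE_g(\varnothing)\le1/n$.

Let $T=(FV)^{-1}FV$ and $K=\Col(T,|T|)$. For $c\in K$, each set $gFV$ contains at most one site of each color. We define $\omega(c)$ in $|T|$ rounds. Let $\xi_{i-1}$ be the partial configuration built before round $i$. In round $i$, each site $p$ with $c(p)=i$ takes the least symbol $a$ which minimizes
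\[
\sum_{g\,:\,p\in gFV}\cE_g\big(\xi_{i-1}\cup\{p\mapsto a\}\big).
\]
This defines a block map. With this value of $a$, put
\[
\delta_c(g,p)=\cE_g\big(\xi_{i-1}\cup\{p\mapsto a\}\big)-\cE_g(\xi_{i-1}).
\]
This vanishes unless $p\in gFV$, and $\delta_{hc}(hg,hp)=\delta_c(g,p)$ for all $h$.

The average of $\cE_g(\xi_{i-1}\cup\{p\mapsto a\})$ over all symbols $a$ is $\cE_g(\xi_{i-1})$. So $\sum_g\delta_c(g,p)\le0$ for every $p$. At most one site of $FV$ is filled in each round, so
\[
\cE_e(\omega(c))=\cE_e(\varnothing)+\sum_p\delta_c(e,p).
\]
For an invariant measure $\nu$ on $K$, it follows that
\[
\int\cE_e(\omega(c))\,d\nu\le\frac1n+\sum_p\int\delta_c(e,p)\,d\nu
=\frac1n+\int\sum_p\delta_c(p^{-1},e)\,d\nu\le\frac1n .
\]
By invariance, the frequency of $u$ in the definition of $\cE_e$ has mean $\omega_*\nu[u]$. So Jensen's inequality gives
\[
\sum_{u\in\Sigma^V}\big(\omega_*\nu[u]-|\Sigma|^{-|V|}\big)^2\le\frac1n.
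\]
Since $V$ and $n$ were arbitrary, the proof is complete.
\end{proof}

We now combine this with the embedding theorem.

\begin{proposition}\label{approx}
Let $X\subset A^G$ be a marker copy, let $\lambda\in\cM$ be supported on $X\times B^G$ for an alphabet $B$, and let $O$ be a neighborhood of $\lambda$. Then there are a marker copy $X'\subset X$ and a block map $\theta\colon X'\to B^G$ such that $(\mathrm{id},\theta)_*\nu\in O$ for every invariant measure $\nu$ on $X'$.
\end{proposition}

\begin{proof}
Let $T$, $m$ and $f\colon K=\Col(T,[m]\times A)\to X$ be as in Lemma~\ref{repair}(1), and let $W$ be a window for $f$. For $c\in\Col(T,m)$ and $x\in A^G$, we have $f(c,x)(e)=x(e)$ whenever $x|_W\in X_W$.

Let $\epsilon>0$. Proposition~\ref{derandom} gives a coloring shift $K'$ and a block map $(\omega_1,\omega_2)\colon K'\to A^G\times B^G$ which sends all invariant measures as close to $\lambda$ as we wish. In particular, we may assume that $\omega_1(\cdot)|_W\notin X_W$ has probability less than $\epsilon$ under each of them. By Lemma~\ref{repair}(2), after replacing $K'$ by a coloring shift with a larger window, there is also a block map $\gamma\colon K'\to\Col(T,m)$.

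Apply Theorem~\ref{embed} to $f$ and $\beta=(\gamma,\omega_1)$. For every invariant measure on $Z_L$, the symbols $\psi(z)(e)$ and $\omega_1\kappa(z)(e)$ differ with probability less than $2\epsilon$. So on any window $V$, the distributions of $(\psi,\omega_2\kappa)$ and $(\omega_1\kappa,\omega_2\kappa)$ differ by at most $2\epsilon|V|$ in total variation. For small $\epsilon$, we may take $X'=\psi(Z_L)$ and $\theta=\omega_2\kappa\psi^{-1}$.
\end{proof}

\begin{theorem}\label{ue}
A generic $X\in\bC$ is uniquely ergodic. Its invariant measure $\mu_X$ lies in $\cM$ and is weakly mixing.
\end{theorem}

\begin{proof}
Fix a window $E$ and $\epsilon>0$, and let $U\subset\bC$ be nonempty and open. Choose a marker copy $X_1$ with $\bC(X_1)\subset U$, and a Bernoulli factor $\lambda$ on $X_1$. Since $\lambda$ is mixing, there is $g\in G$ such that
\begin{equation}\label{wm}
\big|\nu([u]\cap g[v])-\nu[u]\,\nu[v]\big|<\epsilon\quad\text{for all patterns $u,v$ on $E$}
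\end{equation}
holds for $\nu=\lambda$.

Apply Proposition~\ref{approx} with $B$ a single point. We get a marker copy $X'\subset X_1$ all of whose invariant measures satisfy \eqref{wm} and are within $\epsilon$ of $\lambda$ on every pattern on $E$. So there is a dense open set of subshifts whose invariant measures satisfy \eqref{wm} for some $g$ and agree with each other within $2\epsilon$ on $E$.

Intersect these sets over all $E$ and all rational $\epsilon>0$. A subshift in the intersection has at most one invariant measure, and we have seen that it has one in $\cM$. By \eqref{wm}, this measure makes any finite family of sets nearly independent of one of its translates. This is equivalent to weak mixing \cite[Thm.~2.25]{KL}.
\end{proof}

Recall that the \textit{Rokhlin entropy} of an ergodic action is the infimum of the Shannon entropies of its generating partitions.

\begin{corollary}\label{entropy}
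For generic $X\in\bC$ and every $\epsilon>0$, there is a generating clopen partition of $X$ whose Shannon entropy with respect to $\mu_X$ is less than $\epsilon$. So $\mu_X$ has zero Rokhlin entropy, and $X$ has zero topological entropy if $G$ is amenable.
\end{corollary}

\begin{proof}
A generic $X$ embeds in $Z_{R^3}$ for every window $R\neq\{e\}$. In $Z_{R^3}$, the symbol at $e$ is nonzero with probability at most $1/|R|$ by \eqref{density}, and there are at most $|R|^9+1$ labels. So the partition by this symbol has entropy $O(\log|R|/|R|)$. The last assertion follows from the variational principle.
\end{proof}

\subsection{The correspondence theorem}
Recall that actions $a_n$ on $[0,1]$ converge to $a$ if $a_n(g)D\to a(g)D$ in measure for all $g\in G$ and all measurable sets $D$. We use two elementary observations about a measurable map $\eta\colon[0,1]\to A^G$.

\begin{enumerate}
\item[(a)] Let $\eta_n\colon\Omega_n\to A^G$ be measurable maps on standard nonatomic probability spaces, whose laws converge to the law of $\eta$. Then there are isomorphisms $T_n\colon[0,1]\to\Omega_n$ with $\eta_nT_n\to\eta$ in measure. To see this, fix a window $E$, match the sets $\eta^{-1}[u]$ and $\eta_n^{-1}[u]$ for $u\in A^E$ up to a small error, and let $E$ grow slowly with $n$.
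\item[(b)] Suppose that $\eta$ is equivariant for an action $a$, that $\eta_n$ is equivariant for $a_n$, and that $\eta_n\to\eta$ in measure. Then $a_n(g)D\to a(g)D$ whenever $D=\eta^{-1}(C)$ with $C$ clopen. Indeed, $a_n(g)\eta_n^{-1}(C)=\eta_n^{-1}(gC)$. If $\eta$ is an isomorphism onto its image, these sets $D$ are dense in the measure algebra, so $a_n\to a$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{maincorr}]
The space $\cA$ has a dense isomorphism class, so $P$ is meager or residual \cite[Thm.~8.46]{Kec}. Passing to the complement if necessary, it suffices to prove the forward implication. So assume that $P$ is residual.

Let $\bC_0\subset\bC$ be a dense $G_\delta$ set of free, minimal, uniquely ergodic subshifts. On $\bC_0$ the measures $\mu_X$ are nonatomic, and they depend continuously on $X$ by compactness.

Let $\cX$ be the space of pairs $(X,\xi)$, where $X\in\bC_0$ and $\xi\colon[0,1]\to(X,\mu_X)$ is an isomorphism of probability spaces. We give the second coordinate the topology of convergence in measure. That $\xi$ has law $\mu_X$ is a closed condition, and that the preimages of clopen sets are dense in the measure algebra is a $G_\delta$ condition. So $\cX$ is Polish.

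By (a), the projection $p\colon\cX\to\bC_0$ is open. Let $\Theta(X,\xi)$ be the action on $[0,1]$ which makes $\xi$ equivariant. By (b), $\Theta$ is continuous. Since $\mu_X$ is a limit of Bernoulli factors, (a) and (b) also show that $\Theta$ takes values in $\cA$.

\smallskip
We claim that $\Theta^{-1}(O)$ is dense in $\cX$ for every dense open $O\subset\cA$. Since $p$ is open, Corollary~\ref{copies} shows that every nonempty open subset of $\cX$ contains a nonempty set of the form
\[
\mathcal U=\{(Y,\xi)\in\cX\mid Y\subset X_1,\ \xi\in\mathcal V\},
\]
where $X_1\subset A^G$ is a marker copy and $\mathcal V$ is open. Fix $(X_0,\xi_0)\in\mathcal U$ and put $a_0=\Theta(X_0,\xi_0)$.

For an action $a$, let $\eta_a\colon[0,1]\to A^G$ be the $a$-equivariant map with $\eta_a(\cdot)(e)=\xi_0(\cdot)(e)$. Then $\eta_a\to\xi_0$ in measure as $a\to a_0$. Let $\rho\colon\Col(T,m)\times A^G\to X_1$ be a repair map, with window $W$. For any $c$, we have $\rho(c,x)(g)=x(g)$ whenever $x$ agrees on $gW$ with a point of $X_1$.

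Choose $a\in O$ which is isomorphic to the Bernoulli action and close to $a_0$. Let $c\colon[0,1]\to\Col(T,m)$ be a measurable $a$-equivariant map. Then $\zeta=\rho(c,\eta_a)$ is $a$-equivariant and takes values in $X_1$. If $a$ is close enough to $a_0$, then $\zeta\in\mathcal V$, whatever the choice of $c$.

Since $O$ is open, there is a finite partition of $[0,1]$, indexed by an alphabet $B$, with the following property. If $a_n\in\cA$ and $a_n(g)D\to a(g)D$ for all $g$ and all atoms $D$, then $a_n\in O$ for large $n$. Let $\zeta'\colon[0,1]\to B^G$ be the $a$-equivariant coding by this partition. The law $\lambda$ of $(\zeta,\zeta')$ is a Bernoulli factor on $X_1\times B^G$.

By Proposition~\ref{approx} and the density of $\bC_0$, there are subshifts $Y_n\in\bC_0$ contained in $X_1$, and block maps $\theta_n\colon Y_n\to B^G$, such that $(\mathrm{id},\theta_n)_*\mu_{Y_n}\to\lambda$. By (a), there are isomorphisms $\xi_n\colon[0,1]\to(Y_n,\mu_{Y_n})$ with
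\[
(\xi_n,\theta_n\xi_n)\to(\zeta,\zeta')\quad\text{in measure}.
\]
For large $n$ we have $(Y_n,\xi_n)\in\mathcal U$, and (b) gives $\Theta(Y_n,\xi_n)\in O$. This proves the claim.

\smallskip
By the claim, $\Theta^{-1}(P)$ contains a dense $G_\delta$ set $\mathcal G$. The set $p(\mathcal G)$ is analytic, so it has the Baire property. Suppose that it were meager in a nonempty open set $U\subset\bC_0$. Since $p$ is continuous, open and onto, $\mathcal G$ would then be meager in the nonempty open set $p^{-1}(U)$, which is impossible. So $p(\mathcal G)$ is residual, and for each $X\in p(\mathcal G)$ the system $(X,\mu_X)$ is isomorphic to a member of $P$.
\end{proof}

\begin{corollary}\label{model}
A generic action in $\cA$ is isomorphic to $(X,\mu_X)$ for a free, minimal, uniquely ergodic subshift $X\subset\{0,1\}^G$.
\end{corollary}

\begin{proof}
By Theorem~\ref{zeroone}, we may choose $\bC_0$ so that all of its members embed in $\{0,1\}^G$. The set $\Theta(\cX)$ is analytic and isomorphism-invariant, and it contains a copy of $(X,\mu_X)$ for generic $X$. So it is residual by Theorem~\ref{maincorr}.
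\end{proof}

\section{Factors and automorphism groups of generic subshifts in $\bC$}\label{autos}

There are only countably many block maps between full shifts, so in both proofs below we may treat one block map at a time.

\begin{theorem}\label{prime}
For generic $X\in\bC$, every factor map $\phi$ from $X$ onto a subshift satisfies one of the following: $\phi$ is a conjugacy, $\phi$ is constant, or a nontrivial finite normal subgroup of $G$ acts trivially on $\phi(X)$.
\end{theorem}

\begin{proof}
Fix a block map $\phi\colon A^G\to B^G$ and a nonempty open set $U\subset\bC(A^G)$. It suffices to find a nonempty open subset of $U$ on which one of the alternatives holds. Choose a marker copy $X_1$ with $\bC(X_1)\subset U$, and a factor map $f$ from a coloring shift $K$ onto $X_1$.

If $\phi(X_1)$ is not faithful, then by Lemma~\ref{flex}(1) the second or third alternative holds for every subshift of $X_1$.

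Otherwise, apply Theorem~\ref{embed} to the factor map $\phi f$. We get $\Phi\colon Z_L\to K$ such that $\phi f\Phi$ is injective. Then $X'=f\Phi(Z_L)$ is a marker copy inside $X_1$ on which $\phi$ is injective. So the first alternative holds on $\bC(X')$.
\end{proof}

In particular, if $G$ is torsion-free, a generic subshift in $\bC$ has no nontrivial proper symbolic factor. The result on automorphisms rests on the following lemma.

\begin{lemma}\label{rigid}
Let $\phi\colon Z_L\to Z_L$ be a block map with $\phi(Y)=Y$ for every $Y\in\bC(Z_L)$. Then there is a central element $g\in G$ such that $\phi(z)=gz$ for all $z\in Z_L^-$.
\end{lemma}

\begin{proof}
Let $V$ be a window for $\phi$. Take $z\in Z_L^-$ with a marker at $e$, and let $\hat z\in Z_L$ be obtained by changing the label at $e$ to $N$. We first show that the subshift $Y_z=Z_L^-\cup G\hat z$ belongs to $\bC$.

For a window $R\supset L^3$, define a block map on $Z_L^-\times\{0,1\}^G$ as follows. Given $(z',\omega)$, change to $N$ the label of each site $d$ such that $z|_R$ occurs at $d$ in $z'$, and $d$ is the only point of $dR$ where $\omega$ equals $1$. The image $Y_R$ is contained in $Z_L$ and contains $Y_z$. It is therefore faithful, and $Y_R\in\bF$ by Lemma~\ref{repair}. Wherever the label $N$ occurs in a point of $Y_R$, the pattern $\hat z|_R$ occurs. Hence $Y_R\to Y_z$ as $R$ increases to $G$.

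We thus have $\phi(Z_L^-)=Z_L^-$ and $\phi(Y_z)=Y_z$. So $\hat z$ has a preimage in $G\hat z$, which means that $\phi(\hat z)=g\hat z$ for some $g$. The points $\phi(\hat z)$ and $\phi(z)$ agree outside $V$, and $\phi(z)$ omits the label $N$. Therefore $g\in V$, and $\phi(z)$ agrees with $gz$ outside $V$.

It follows that the clopen set $\{z\in Z_L^-\mid z(e)\ne0\}$ is covered by the finitely many closed sets
\[
C_g=\{z\in Z_L^-\mid \phi(z)\text{ agrees with }gz\text{ outside }V\},\qquad g\in V.
\]
Some $C_g$ has nonempty interior. So there are $z_0\in Z_L^-$ and a window $R$ such that $C_g$ contains every point of $Z_L^-$ which agrees with $z_0$ on $R$.

Let $z\in Z_L^-$ be arbitrary. Take the labeled markers of $z_0$ in $RL$ together with those of $z$ outside $RL^4$. They satisfy (M1) and (M2), so they can be completed to a point $z'\in Z_L^-$. The completion adds no marker in $R$ or outside $RL^5$. Hence $z'\in C_g$, and $z'$ agrees with $z$ outside $RL^5$.

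Consequently, for all $p$ outside a finite set which does not depend on $z$,
\[
\phi(z)(p)=\phi(z')(p)=z'(g^{-1}p)=z(g^{-1}p).
\]
Replacing $z$ by $pz$, we obtain $\phi(z)(e)=z(p^{-1}g^{-1}p)$ for all $z\in Z_L^-$ and all but finitely many $p$.

The coordinate functions on $Z_L^-$ are distinct, so $p^{-1}g^{-1}p$ is constant on a cofinite set. Thus some coset of the centralizer of $g$ is cofinite. Since $G$ is infinite, $g$ is central. Finally $\phi(z)(e)=z(g^{-1})$, which gives $\phi(z)=gz$.
\end{proof}

\begin{theorem}\label{aut}
For generic $X\in\bC$, every block map $X\to X$ is the shift by a central element of $G$. In particular, the automorphism group of $X$ is isomorphic to the center of $G$.
\end{theorem}

\begin{proof}
A generic subshift is minimal, so its endomorphisms are onto. It is also faithful. So it suffices to fix a block map $\phi\colon A^G\to A^G$ and show that the following set is nowhere dense: the set of $Y\in\bC(A^G)$ such that $\phi(Y)=Y$ and $\phi|_Y$ is not a central shift.

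Let $U\subset\bC(A^G)$ be nonempty and open. The condition $\phi(Y)=Y$ is closed. So either it fails on a nonempty open subset of $U$, and we are done, or it holds on all of $U$.

In the second case, choose a conjugacy $\psi\colon Z_L\to X_1$ with $\bC(X_1)\subset U$. Lemma~\ref{rigid} applies to $\psi^{-1}\phi\psi$, so $\phi$ is a central shift on $\psi(Z_L^-)$. Hence it is a central shift on every member of the nonempty open set $\bC(\psi(Z_L^-))\subset U$.
\end{proof}

\end{document}
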